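\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\eps}{\varepsilon}

\title{\bf Groups acting geometrically on finite rank\\ median spaces are Helly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finitely generated group acting properly and coboundedly on a median space of finite rank $n$ acts properly and cocompactly on a locally finite Helly graph of combinatorial dimension at most $n$. In particular such a group is biautomatic. This extends the theorem of Niblo and Reeves from CAT$(0)$ cube complexes to median spaces of finite rank, and it fails in infinite rank. Without assuming coboundedness, we show that an action which preserves a net in a complete connected median space of finite rank has a polyhedral injective model. Both results rest on a finiteness theorem for the walls determined by median morphisms to the real line.
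\end{abstract}

\tableofcontents

\section{Introduction}

A geometric action on a CAT$(0)$ cube complex provides a group with two things: a geometry of nonpositive curvature, and a finite combinatorial description of that geometry. The second is the source of the theorem of Niblo and Reeves that such groups are biautomatic (\cite{NR}, see also \cite{Sw}). A general framework for it is given by \emph{Helly graphs}, the connected graphs in which every family of pairwise intersecting balls has a common vertex. A group is \emph{Helly} if it acts properly and cocompactly on a locally finite Helly graph. Cocompactly cubulated groups are Helly, and Helly groups are biautomatic \cite[Theorems 1.1 and 1.5]{CCGHO}.

Median spaces are the non-discrete counterparts of CAT$(0)$ cube complexes. A metric space is median if any three of its points admit a unique point lying between each two of them. Its rank plays the role of the dimension. Examples of finite rank include $\RR$-trees, their finite $\ell^1$-products, and the universal cover of a surface carrying two transverse measured foliations.

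The geometric half of the cubical theory is known to survive in finite rank. Bowditch showed that a complete connected median space of finite rank carries a canonical CAT$(0)$ metric \cite{BowCAT} and a canonical injective metric \cite{BowInj}. Fioravanti proved a Tits alternative \cite{FioTits} and a superrigidity theorem \cite{FioSuper}. The combinatorial half is the subject of a question of Chatterji and Dru\c{t}u \cite{CD}: can a geometric action on a median space of finite rank be traded for one on a CAT$(0)$ cube complex?

With this question in view, Messaci \cite{Mes} proved that the isometry group of an irreducible, complete, connected, locally compact median space of finite rank has discrete orbits, under minimality and non-elementarity assumptions. He also explained why a discrete orbit does not readily yield a discrete model. The median subalgebra that it generates can be dense, and there may be no invariant locally finite family of walls. Both phenomena occur for a lattice in generic position in $(\RR^2,\ell^1)$.

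We show that a discrete model always exists among Helly graphs. An isometric action is called \emph{proper} if every bounded set meets its translate under only finitely many group elements, and \emph{cobounded} if some ball has translates covering the space.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a finitely generated group acting properly and coboundedly on a median space of finite rank $n$. Then $\Gamma$ acts properly and cocompactly on a locally finite Helly graph of combinatorial dimension at most $n$. In particular, $\Gamma$ is biautomatic.
\end{thm}

Finite generation is automatic when the space is connected. No local compactness, minimality or extension property of geodesics is required.

The closest earlier results are those of Bowditch, by which a group acting geometrically on a connected median space of finite rank acts geometrically on a CAT$(0)$ space and on an injective space. Neither property implies biautomaticity, as shown by Leary--Minasyan \cite{LM} and Hughes--Valiunas \cite{HV}. The group of Hughes and Valiunas also shows that Theorem \ref{thm:main} is false in infinite rank (Example \ref{ex:HV}). Since some Helly groups are not cubulated, Theorem \ref{thm:main} does not decide the cubical question itself. It shows that every consequence of cocompact cubulation which passes through Helly graphs holds for median spaces of finite rank.

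The graph is obtained from a polyhedral model, which exists for a much larger class of actions. We denote by $\sigma$ the $\ell^\infty$-metric of a median space, recalled in Subsection \ref{sub:sigma}; it is bi-Lipschitz to the median metric. A \emph{net} is a coarsely dense subset which meets every ball in a finite set. A \emph{polyhedron} is a finite union of compact convex polytopes in some $(\RR^N,\ell^\infty)$.

\begin{thm}\label{thm:model}
Let $X$ be a complete connected median space of finite rank $n$, and let $G$ be a group acting by isometries on $X$ and preserving a net $Z$.
\begin{enumerate}
\item The group $G$ acts by isometries on an injective metric space $T$ whose closed balls are isometric to polyhedra of dimension at most $n$. There is an equivariant isometric embedding $(Z,\sigma)\to T$ with coarsely dense image.
\item If $Z$ consists of finitely many orbits, then $G$ acts cocompactly on a locally finite Helly graph $Y$ of combinatorial dimension at most $n$, and there is an equivariant quasi-isometry $Z\to Y$.
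\end{enumerate}
\end{thm}

Point stabilizers may be infinite here. Hence the theorem extracts a combinatorial structure from the discrete orbits found in \cite[Theorem 1.2]{Mes}.

\begin{cor}\label{cor:isom}
Let $X$ be a complete connected locally compact median space of finite rank, and let $G\leq\mathrm{Isom}(X)$ be a subgroup all of whose orbits are discrete. Then $G$ preserves a net, so it has a polyhedral model as in Theorem \ref{thm:model}(1). If $G$ is cocompact, it acts cocompactly on a locally finite Helly graph quasi-isometric to $X$.
\end{cor}

The main new ingredient is a property of walls which involves no group. A \emph{contraction} of $X$ is a $1$-Lipschitz median morphism $f:X\to\RR$. We say that a halfspace $\hh$ \emph{fits $f$ at level $c$} if $f\geq c$ on $\hh$ and $f\leq c$ on the complement $\hh^c$.

\begin{thm}\label{thm:walls}
Let $X$ be a connected median space of finite rank, let $p,q\in X$ and let $0\leq\alpha<\beta$. There is a finite set $\HH$ of closed halfspaces such that every contraction $f$ with $f(p)=0$ and $f(q)\geq\beta$ is fitted by a member of $\HH$ at some level in $(\alpha,\beta)$.
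\end{thm}

The orbits of these halfspaces need not be locally finite. We therefore cut them down to bounded convex sets, and define $T$ as the tight span of the distances between these sets. Theorem \ref{thm:walls} implies that each ball of $T$ is determined by finitely many of these distances. In this respect it replaces the stable intervals of Lang \cite{Lang}, on which the Helly criterion \cite[Theorem 1.2]{CCGHO} is based.

In the cobounded case, $T$ is then governed by finitely many real parameters subject to linear conditions. We move the parameters to rational values, in the spirit of the rational approximation of measured laminations \cite{MS}, and take the lattice points of the resulting space. The local-to-global theorem of Chalopin, Chepoi, Hirai and Osajda \cite{CCHO} shows that these points form a Helly graph.

\subsection{Structure of the paper}

Section \ref{sec:prelim} gathers what we need on median spaces, the $\ell^\infty$-metric, tight spans and Helly graphs. In Section \ref{sec:walls} we prove Theorem \ref{thm:walls} and build the family of convex sets. Sections \ref{sec:model} and \ref{sec:graph} prove the two parts of Theorem \ref{thm:model}. The last section discusses the hypotheses of Theorem \ref{thm:main} and deduces it, together with Corollary \ref{cor:isom}.

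\section{Preliminaries}\label{sec:prelim}

\subsection{Median spaces}

In a metric space $(X,d)$, the \textbf{\textit{interval}} $[x,y]$ is the set of points $z$ with $d(x,z)+d(z,y)=d(x,y)$. The space is \textbf{\textit{median}} if $[x,y]\cap[y,z]\cap[z,x]$ is always a single point $m(x,y,z)$. A \textbf{\textit{median morphism}} is a map commuting with $m$.

A subset is \textbf{\textit{convex}} if it contains the interval between any two of its points. It is a \textbf{\textit{halfspace}} if its complement is convex as well; we allow $\emptyset$ and $X$. Two halfspaces $\hh,\kk$ are \textbf{\textit{transverse}} if each of $\hh,\hh^c$ meets each of $\kk,\kk^c$. The \textbf{\textit{rank}} is the supremum of the sizes of families of pairwise transverse halfspaces other than $\emptyset$ and $X$. Equivalently, it is the supremum of the $k$ such that $\{0,1\}^k$ embeds in $X$ by a median morphism.

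We use the following standard facts about a complete median space $X$.
\begin{itemize}
\item[(M1)] Every nonempty closed convex subset $C$ has a \textbf{\textit{gate projection}} $\pi_C:X\to C$. It is a $1$-Lipschitz median morphism, and $\pi_C(x)\in[x,c]$ for all $c\in C$. The projection onto $[x,y]$ is $m(x,y,\cdot)$. For two such subsets $C,D$ there are $c\in C$ and $c'\in D$ with $\pi_C(c')=c$ and $\pi_D(c)=c'$. See \cite[Section 2]{FioRoller} and \cite[Section 2.1]{FioTits}.
\item[(M2)] Finitely many pairwise intersecting convex subsets have a common point \cite[Theorem 2.2]{Rol}.
\item[(M3)] If $X$ is connected, it is geodesic \cite[Lemma 13.3.2]{BowBook}.
\item[(M4)] If $X$ has finite rank $n$, every interval embeds isometrically in $(\RR^n,\ell^1)$ \cite[Proposition 2.19]{FioRoller}.
\item[(M5)] If $X$ has finite rank, it embeds isometrically and $\mathrm{Isom}(X)$-equivariantly in a complete connected median space of the same rank \cite[Section 2.3]{FioTits}.
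\end{itemize}
The completion of a median space is median \cite[Proposition 2.21]{CDH}. It has the same rank, since as a median algebra it is a quotient of a subalgebra of an ultrapower, and none of these operations raises a finite rank.

\subsection{The \texorpdfstring{$\ell^\infty$}{l-infinity}-metric}\label{sub:sigma}

Let $X$ be a complete connected median space of finite rank $n$. A function $f:X\to\RR$ is a median morphism if and only if all the sets $\{f>c\}$ are halfspaces, and then so are the sets $\{f\geq c\}$. The contractions which vanish at a given point form a compact set for the topology of pointwise convergence. Following Bowditch \cite{BowInj} (see also \cite{HHP}), we set
\[
\sigma(x,y):=\max\{f(y)-f(x)\ |\ f\text{ is a contraction}\}.
\]
Composing the projection onto $[x,y]$ with the coordinates given by (M4), we obtain $\sigma\leq d\leq n\sigma$. Thus $\sigma$ is a complete metric, invariant under the isometries of $d$. Every contraction is $1$-Lipschitz for $\sigma$.

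We write $B(x,r)$ for the closed $\sigma$-ball, and $\sigma(C,D)$ for the infimum of $\sigma$ on $C\times D$. The next lemma contains Bowditch's theorem that $\sigma$ is injective. We include a proof, as we need it for convex sets and not only for points.

\begin{lem}\label{lem:sigma}
Let $C,D\subseteq X$ be nonempty closed convex subsets.
\begin{enumerate}
\item The infimum $\sigma(C,D)$ is attained. There is a contraction $f:X\to[0,\sigma(C,D)]$ equal to $0$ on $C$ and to $\sigma(C,D)$ on $D$.
\item The set $N_r(C):=\{x\ |\ \sigma(x,C)\leq r\}$ is closed and convex for every $r\geq0$.
\item The metric $\sigma$ is geodesic.
\item Let $(C_i)$ be a family of nonempty bounded closed convex subsets, and let $r_i\geq0$ satisfy $r_i+r_j\geq\sigma(C_i,C_j)$ for all $i,j$. Then some $x\in X$ satisfies $\sigma(x,C_i)\leq r_i$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $c,c'$ as in (M1), and a contraction $g$ with $g(c)=0$ and $g(c')=\sigma(c,c')$. The map $m(c,c',\cdot)$ sends $C$ to $c$ and $D$ to $c'$. Hence $f:=g(m(c,c',\cdot))$ is a contraction with values in $[0,\sigma(c,c')]$, equal to $0$ on $C$ and to $\sigma(c,c')$ on $D$. In particular $\sigma(C,D)=\sigma(c,c')$.

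(2) By (1) applied to $C$ and a singleton, $N_r(C)$ is the intersection of the sets $\{f\leq r\}$, where $f$ ranges over the contractions vanishing on $C$.

(3) By completeness it suffices to find midpoints. Let $x\neq y$, $r:=\sigma(x,y)/2$ and $s:=\sigma(B(x,r),y)>0$. Since $s$ is attained, it is enough to show that $s\leq r$. By (1) and (2) there is a contraction $g$ which vanishes on $B(x,r)$ and has $g(y)=s$. For $0<\eta<s$, the closed halfspace $K:=\{g\geq\eta\}$ misses $B(x,r)$, so $\rho:=\sigma(x,K)\geq r$. Take a contraction $f\leq\rho$ with $f(x)=0$ and $f=\rho$ on $K$, and put
\[
F:=f+\max(g-\eta,0).
\]
The set $\{F>c\}$ equals $\{f>c\}$ if $c<\rho$, and $\{g>\eta+c-\rho\}$ if $c\geq\rho$. So $F$ is a median morphism. It is $1$-Lipschitz for $d$ on each of the closed sets $\{g\leq\eta\}$ and $K$, hence on $X$ by (M3). Therefore $2r\geq F(y)-F(x)\geq r+s-\eta$, and we let $\eta$ tend to $0$.

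(4) The sets $N_{r_i}(C_i)$ intersect pairwise by (1) and (3), so their finite intersections $K$ are nonempty by (2) and (M2). Fix $o\in X$. For $K'\subseteq K$ we have $d(\pi_K(o),\pi_{K'}(o))=d(o,K')-d(o,K)$. The numbers $d(o,K)$ increase as $K$ decreases, and they are bounded. Thus the points $\pi_K(o)$ satisfy the Cauchy condition, and their limit lies in every $N_{r_i}(C_i)$.
\end{proof}

\subsection{Tight spans and Helly graphs}\label{sub:tight}

A metric space is \textbf{\textit{injective}} if closed balls with centres $x_i$ and radii $r_i$ have a common point whenever $d(x_i,x_j)\leq r_i+r_j$ for all $i,j$. Injective spaces are contractible \cite{Lang}. We will use tight spans of functions that need not satisfy the triangle inequality. These were introduced by Hirai \cite{Hir}; see also \cite{BHMS}.

\begin{defi}
A \textbf{\textit{distance}} on a set $A$ is a symmetric function $\delta:A\times A\to[0,\infty)$ vanishing on the diagonal.
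\begin{itemize}
\item A function $t:A\to\RR$ is \textbf{\textit{admissible}} if $t(a)+t(b)\geq\delta(a,b)$ for all $a,b$. This forces $t\geq0$. If equality holds, $b$ is a \textbf{\textit{partner}} of $a$ for $t$.
\item The function $t$ is \textbf{\textit{tight}} if $t(a)=\sup_{b}(\delta(a,b)-t(b))$ for all $a$. The \textbf{\textit{tight span}} $T(A,\delta)$ is the set of tight functions, with the metric $\|s-t\|:=\sup|s-t|$.
\item An element $z\in A$ is \textbf{\textit{pointlike}} if $\delta(a,b)\leq\delta(a,z)+\delta(z,b)$ for all $a,b$.
\end{itemize}
\end{defi}

The following properties are well known for metrics \cite[Section 3]{Lang}, and the triangle inequality plays no part in their proofs.

\begin{lem}\label{lem:tight}
Let $\delta$ be a distance on $A$.
\begin{enumerate}
\item The tight functions are the minimal admissible functions, and every admissible function lies above a tight one.
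\item Let $t_i$ be tight and let $r_i\geq 0$ satisfy $\|t_i-t_j\|\leq r_i+r_j$ for all $i,j$. Then some tight $t$ satisfies $\|t-t_i\|\leq r_i$ for all $i$.
\item If $z$ is pointlike, then $\delta(z,\cdot)$ is tight and $\|t-\delta(z,\cdot)\|=t(z)$ for every tight $t$.
\item If $s,t$ are tight and $b$ is a partner of $a$ for $s$, then $s(a)-t(a)\leq t(b)-s(b)$.
\end{enumerate}
If $\delta$ and the data in (1) or (2) take values in $\eps\ZZ$ for some $\eps>0$, the resulting tight function can be chosen with values in $\eps\ZZ$.
\end{lem}

\begin{proof}
Write $t^*(a):=\sup_b(\delta(a,b)-t(b))$, so that $t$ is admissible if and only if $t\geq t^*$. If $t$ is tight and $s\leq t$ is admissible, then $s\geq s^*\geq t^*=t$. If $t$ is admissible and $t(a)>t^*(a)$, then $t(a)>0$, and $t(a)$ can be lowered to $\max(t^*(a),0)$ without losing admissibility. Zorn's lemma now gives (1), among real valued as well as among $\eps\ZZ$-valued functions.

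Observe that if $s,t$ are tight and $s\leq t+r$, then $s=s^*\geq t^*-r=t-r$, so $\|s-t\|\leq r$. For (2), the function $\inf_i(t_i+r_i)$ is admissible, because
\[
t_i(a)+r_i+t_j(b)+r_j\geq t_i(a)+t_i(b)\geq\delta(a,b).
\]
By the observation, any tight function below it is as required. For (3), the function $\delta(z,\cdot)$ is admissible and $z$ is a partner of every element, so it is tight. We have $\delta(z,\cdot)\leq t+t(z)$, and the two functions differ by $t(z)$ at $z$. Finally, (4) follows from $s(a)=\delta(a,b)-s(b)$ and $t(a)\geq\delta(a,b)-t(b)$.
\end{proof}

Thus $T(A,\delta)$ is an injective metric space whenever $A$ is finite or has a pointlike element. If $A$ is finite, $T(A,\delta)$ is a polyhedron: it is the union, over all maps $\phi:A\to A$, of the polytopes
\begin{equation}\label{eq:polytope}
P_\phi:=\{t\text{ admissible}\ |\ \phi(a)\text{ is a partner of }a\text{ for all }a\in A\}.
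\end{equation}
When $\delta$ is a metric, $T(A,\delta)$ is the injective hull of $A$, and it embeds isometrically in every injective space containing $A$ \cite[Section 3]{Lang}. The \textbf{\textit{combinatorial dimension}} of a metric space is the supremum of the dimensions of the tight spans of its finite subsets. For a graph, it is that of its vertex set.

\begin{exm}\label{ex:lattice}
Let $A$ be finite and let $\delta$ take values in $\eps\ZZ$. Join two $\eps\ZZ$-valued tight functions by an edge when $\|s-t\|=\eps$. By Lemma \ref{lem:tight}(2), applied first to pairs of balls, the resulting finite graph has path metric $\|s-t\|/\eps$ and is Helly.
\end{exm}

A ball in a Helly graph spans an isometrically embedded Helly graph, as one sees by adding it to any family of balls centred in it. A graph is \textbf{\textit{clique-Helly}} if every family of pairwise intersecting maximal cliques has a common vertex. We will need the following local-to-global theorem.

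\begin{thm}[{\cite[Chapter 3]{CCHO}}]\label{thm:CCHO}
A connected locally finite graph is Helly if and only if it is clique-Helly and its clique complex is simply connected.
\end{thm}

\section{A finiteness property of walls}\label{sec:walls}

Subsection \ref{sub:walls} proves Theorem \ref{thm:walls}. In Subsection \ref{sub:family} we turn the halfspaces that it provides into an invariant, locally finite family of convex sets.

\subsection{Proof of Theorem \ref{thm:walls}}\label{sub:walls}

The point is that all contractions close enough to a given one share a wall.

\begin{lem}\label{lem:rigid}
Let $X$ be a median space of finite rank, and let $f_0$ be a contraction whose image contains $[\alpha,\beta]$, where $\alpha<\beta$. There are a closed halfspace $\hh$, a finite set $F\subseteq X$ and $\eta>0$ such that every contraction $f$ with $|f-f_0|<\eta$ on $F$ is fitted by $\hh$ at some level in $(\alpha,\beta)$.
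\end{lem}

\begin{proof}
For $a<b$, say that a halfspace $\kk$ \emph{crosses} $[a,b]$ if each of $\kk$ and $\kk^c$ meets both $\{f_0\leq a\}$ and $\{f_0\geq b\}$. It then crosses every nondegenerate subinterval. Choose a nondegenerate interval $[a,b]\subseteq[\alpha,\beta]$ and pairwise transverse halfspaces $\kk_1,\dots,\kk_k$ crossing it, with $k\geq0$ as large as possible over all such choices. This can be done because the rank is finite. Set
\[
c_0:=\frac{a+b}{2},\qquad \eta:=\frac{b-a}{8},\qquad \hh:=\{f_0\geq c_0\}.
\]
Let $F$ consist of four points for each $\kk_i$ witnessing that it crosses $[a,b]$, together with points $x_a,x_b,x_-,x_+$ at which $f_0$ takes the values $a$, $b$, $c_0-\eta$, $c_0+\eta$.

Let $f$ be a contraction with $|f-f_0|<\eta$ on $F$. Put $\lambda:=\inf_{\hh}f$ and $\mu:=\sup_{\hh^c}f$, which could a priori be infinite. Evaluating $f$ at $x_+$ and $x_-$ gives
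\begin{equation}\label{eq:lambda}
\lambda<c_0+2\eta\qquad\text{and}\qquad\mu>c_0-2\eta.
\end{equation}
If $\mu\leq\lambda$, then $\hh$ fits $f$ at level $\lambda$, which lies in $(a,b)$ by \eqref{eq:lambda}, and we are done.

Suppose instead that $\lambda<\mu$. By \eqref{eq:lambda} there is $c\in(\lambda,\mu)$ with $|c-c_0|<2\eta$. Consider the halfspace $\kk:=\{f>c\}$. It contains the points of $F$ where $f_0\geq b=c_0+4\eta$, and its complement contains the points of $F$ where $f_0\leq a=c_0-4\eta$. Hence $\kk$ is transverse to every $\kk_i$, and we have $x_b\in\kk$ and $x_a\in\kk^c$.

Since $\lambda<c$, the set $\kk^c$ contains a point $u$ with $f_0(u)\geq c_0$. Since $c<\mu$, the set $\kk$ contains a point $v$ with $f_0(v)<c_0$. Put $a':=\max(a,f_0(v))<c_0$. The points $v,x_b\in\kk$ and $x_a,u\in\kk^c$ show that $\kk$ crosses $[a',c_0]$. So the $k+1$ pairwise transverse halfspaces $\kk,\kk_1,\dots,\kk_k$ all cross $[a',c_0]$, contrary to the choice of $k$.
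\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walls}]
The contractions $f$ with $f(p)=0$ and $f(q)\geq\beta$ form a compact set for the topology of pointwise convergence. As $X$ is connected, the image of each of them contains $[\alpha,\beta]$. Lemma \ref{lem:rigid} gives each of them an open neighbourhood on which a single halfspace suffices, and finitely many of these neighbourhoods cover the set.
\end{proof}

\subsection{A locally finite family of convex sets}\label{sub:family}

From here to the end of Section \ref{sec:graph}, we let $X$, $G$ and $Z$ be as in Theorem \ref{thm:model}. After rescaling the metric, we assume that every point of $X$ is at $\sigma$-distance at most $1$ from some point of $Z$.

\begin{prop}\label{prop:family}
There is a $G$-invariant set $\CC$ of nonempty bounded closed convex subsets of $X$ with the following properties.
\begin{enumerate}
\item It contains $\{z\}$ for every $z\in Z$.
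\item Every bounded subset of $X$ meets only finitely many members of $\CC$.
\item Let $x\in X$, $C,D\in\CC$ and $0\leq\eta\leq1$ satisfy $\sigma(x,C)+\sigma(x,D)\leq\sigma(C,D)+\eta$. Then there is $H\in\CC$ with
\[
\sigma(x,H)\leq6\qquad\text{and}\qquad\sigma(x,C)+\sigma(x,H)\leq\sigma(C,H)+\eta.
\]
\end{enumerate}
\end{prop}

It is essential that the error $\eta$ in (3) does not increase. To deal with infinite stabilizers we first record a lemma, whose argument is taken from \cite[Section 6.3]{Mes}.

\begin{lem}\label{lem:orbit}
Let $\hh$ be a closed halfspace with $p\notin\hh$ and $q\in\hh$. Its orbit under the group of isometries fixing $p$ and $q$ has at most $n$ elements.
\end{lem}

\begin{proof}
Let $\hh_1\subseteq\hh_2$ belong to the orbit. They are at the same $d$-distance from $p$, so by (M1) the point $p$ has the same projection $w$ onto both. If $x\in\hh_2$, then $w\in[p,x]\cap\hh_1$, and the convexity of $\hh_1^c$ forces $x\in\hh_1$. Thus $\hh_1=\hh_2$. Distinct members of the orbit are therefore not nested. They all contain $q$ and miss $p$, so they are pairwise transverse.
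\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
For each pair $(p,q)\in Z^2$ with $\sigma(p,q)\leq8$, let $\HH(p,q)$ be given by Theorem \ref{thm:walls} with $\alpha=1$ and $\beta=3$. A halfspace which fits one of the relevant contractions at a level in $(1,3)$ contains $q$ and misses $p$; we discard all the others. By Lemma \ref{lem:orbit}, we can enlarge $\HH(p,q)$ to a finite set invariant under the stabilizer of $(p,q)$. Doing this for one pair in each orbit and translating, we may assume that $\HH(gp,gq)=g\HH(p,q)$ for all $g\in G$.

Let $\CC$ consist of the singletons of $Z$ and of the sets $\hh\cap B(p,8)$ with $\hh\in\HH(p,q)$. Such a set contains $q$, and it is closed and convex by Lemma \ref{lem:sigma}(2). Property (2) holds because $Z$ meets every ball in a finite set.

We turn to (3). If $\sigma(x,D)\leq6$ we take $H=D$, so assume that $\sigma(x,D)>6$. By Lemma \ref{lem:sigma} there is a contraction $f$, constant on $C$ and on $D$, with $f(D)-f(C)=\sigma(C,D)$. The numbers
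\[
\eta_1:=\sigma(x,C)-\big(f(x)-f(C)\big),\qquad \eta_2:=\sigma(x,D)-\big(f(D)-f(x)\big)
\]
are nonnegative and have sum at most $\eta$. Let $\gamma$ be a unit speed $\sigma$-geodesic from $x$ to a nearest point of $D$. As $f$ is $1$-Lipschitz for $\sigma$, we have for all $s\in[0,6]$
\begin{equation}\label{eq:speed}
f(\gamma(s))\geq f(D)-\big(\sigma(x,D)-s\big)=f(x)+s-\eta_2.
\end{equation}

Choose $p,q\in Z$ with $\sigma(p,x)\leq1$ and $\sigma(q,\gamma(6))\leq1$, so that $\sigma(p,q)\leq8$. Adding a constant to $f$, we assume that $f(p)=0$. Then $|f(x)|\leq1$, and \eqref{eq:speed} gives $f(q)\geq f(\gamma(6))-1\geq3$. Hence some $\hh\in\HH(p,q)$ fits $f$ at a level $c\in(1,3)$. Put
\[
H:=\hh\cap B(p,8)\in\CC,\qquad s_0:=c-f(x)+\eta_2\in(0,5).
\]
For $s\in(s_0,6]$ we have $f(\gamma(s))>c$ by \eqref{eq:speed}, so $\gamma(s)\in\hh$. Since $\hh$ is closed, $\gamma(s_0)\in H$, and so $\sigma(x,H)\leq s_0\leq6$. Finally $f\geq c$ on $H$, whence
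\[
\sigma(C,H)\geq c-f(C)=s_0-\eta_2+\sigma(x,C)-\eta_1\geq\sigma(x,H)+\sigma(x,C)-\eta.\qedhere
\]
\end{proof}

\section{The polyhedral model}\label{sec:model}

This section proves the first part of Theorem \ref{thm:model}. Fix $\CC$ as in Proposition \ref{prop:family} and set
\[
\delta(C,D):=\sigma(C,D),\qquad T:=T(\CC,\delta).
\]
The group $G$ acts on $T$ by permuting coordinates. We identify $z\in Z$ with $\{z\}\in\CC$, which is pointlike. Every $x\in X$ defines an admissible function $\delta_x:C\mapsto\sigma(x,C)$.

\subsection{Partners at bounded distance}

\begin{prop}\label{prop:partners}
The following hold.
\begin{enumerate}
\item Let $A\subseteq\CC$ and $t\in T(A,\delta)$. There is $x\in X$ such that $\delta_x\in T$ and $\delta_x|_A=t$.
\item Every $t\in T$ satisfies $t(z)\leq1$ for some $z\in Z$.
\item For every $t\in T$, every $C\in\CC$ has a partner $H$ with $t(H)\leq6$.
\item If $A\subseteq\CC$ is finite, then $T(A,\delta)$ has dimension at most $n$.
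\end{enumerate}
\end{prop}

\begin{proof}
(1) Lemma \ref{lem:sigma}(4) gives $y\in X$ with $\delta_y\leq t$ on $A$. Take $s\in T$ with $s\leq\delta_y$. The same lemma gives $x\in X$ with $\delta_x\leq s$. By the minimality of $s$ and of $t$, we get $\delta_x=s$ and $s|_A=t$.

(2) By (1) with $A=\CC$, we have $t=\delta_x$ for some $x\in X$. Take $z\in Z$ with $\sigma(x,z)\leq1$.

(3) Write again $t=\delta_x$, and let $0<\eta\leq1$. As $t$ is tight, some $D\in\CC$ satisfies $t(C)+t(D)\leq\delta(C,D)+\eta$. Proposition \ref{prop:family}(3) yields $H\in\CC$ with $t(H)\leq6$ and $t(C)+t(H)\leq\delta(C,H)+\eta$. Only finitely many $H$ satisfy $t(H)\leq 6$. One of them works for arbitrarily small $\eta$, and it is a partner of $C$.

(4) Consider a polytope $P_\phi$ as in \eqref{eq:polytope}. For $C\in A$, let $f_C$ be a contraction equal to $0$ on $C$ and to $\delta(C,\phi(C))$ on $\phi(C)$. If $t\in P_\phi$ and $x$ is given by (1), then
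\[
t(C)=\delta(C,\phi(C))-t(\phi(C))\leq f_C(x)\leq t(C).
\]
So $P_\phi$ lies in the image of the map $(f_C)_{C\in A}:X\to\RR^A$. If $P_\phi$ has dimension $k$, there are $k$ coordinates $C_1,\dots,C_k$ such that the projection of $P_\phi$ to them has an interior point $(c_1,\dots,c_k)$. The halfspaces $\{f_{C_i}>c_i\}$ are then different from $\emptyset$ and $X$, and pairwise transverse. Hence $k\leq n$.
\end{proof}

\subsection{Proof of the first part of Theorem \ref{thm:model}}

For $z\in Z$ and $R\geq0$, let $A(z,R)$ be the finite set of those $C\in\CC$ with $\delta(z,C)\leq R$.

\begin{lem}\label{lem:restrict}
Let $r\geq0$ and $R\geq r+6$. Restriction to $A(z,R)$ is an isometry from $\{t\in T\ |\ t(z)\leq r\}$ onto $\{t\in T(A(z,R),\delta)\ |\ t(z)\leq r\}$.
\end{lem}

\begin{proof}
If $t(z)\leq r$ and $t(H)\leq6$, then $\delta(z,H)\leq R$. So by Proposition \ref{prop:partners}(3), every member of $\CC$ has a partner for $t$ in $A(z,R)$. It follows that the restriction of $t$ is tight and, by Lemma \ref{lem:tight}(4), that restriction preserves distances. It is onto by Proposition \ref{prop:partners}(1).
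\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}(1)]
By Lemma \ref{lem:tight}, the space $T$ is injective, it contains $\delta_z$ for each $z\in Z$, and $\|t-\delta_z\|=t(z)$ for $t\in T$. Thus $z\mapsto\delta_z$ is an equivariant isometric embedding of $(Z,\sigma)$. Its image is $1$-dense by Proposition \ref{prop:partners}(2). By Lemma \ref{lem:restrict} and Proposition \ref{prop:partners}(4), every closed ball centred at $\delta_z$ is isometric to a polyhedron of dimension at most $n$. Any other closed ball is contained in one of these, and is the intersection of that polyhedron with a cube.
\end{proof}

\section{Construction of the Helly graph}\label{sec:graph}

We now assume that $Z$ consists of finitely many orbits, and prove the second part of Theorem \ref{thm:model}. We view the finite tight spans of Lemma \ref{lem:restrict} as charts, deform them to rational ones, and glue their lattice points together.

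\subsection{Rational perturbation}

Write $A_z:=A(z,30)$. There are finitely many $G$-orbits, say $N$, of two-element subsets of $\CC$ which are contained in some $A_z$. A nonnegative $G$-invariant function $\delta'$ on these pairs is thus a point of $\RR^N$. It defines a distance on every $A_z$, and we put
\[
Q_z(\delta'):=\{t\in T(A_z,\delta')\ |\ t(z)\leq10\}.
\]
The sets $A_z$ stay fixed when $\delta'$ varies. To compare different charts, we define the \textbf{\textit{truncation}} of $t\in Q_z(\delta')$ to be the function $\bar t:\CC\to[0,20]$ which equals $\min(t,20)$ on $A_z$ and $20$ outside $A_z$. Let $\bar Q_z(\delta')$ be the set of these truncations.

\begin{prop}\label{prop:rational}
There is a rational valued $\delta'$ such that the following hold for every $z\in Z$.
\begin{itemize}
\item[(C1)] The element $z$ is pointlike in $(A_z,\delta')$, and $|\delta'-\delta|\leq1$ on $A_z\times A_z$.
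\item[(C2)] For every $t\in Q_z(\delta')$, each $C\in A_z$ has a partner $H\in A_z$ with $t(H)\leq6$, and some $w\in Z\cap A_z$ satisfies $t(w)\leq1$.
\item[(C3)] If $t\in Q_z(\delta')$ and $w\in Z\cap A_z$ satisfy $t(w)\leq10$, then $\bar t\in\bar Q_w(\delta')$.
\item[(C4)] The polyhedron $T(A_z,\delta')$ has dimension at most $n$.
\end{itemize}
\end{prop}

\begin{proof}
Let $S\subseteq\RR^N$ be the set of those $\delta'$ which satisfy all these conditions, except possibly the bound $|\delta'-\delta|\leq1$.

We first check that $\delta\in S$. Each $z$ is pointlike for $\delta$, and (C4) is Proposition \ref{prop:partners}(4). Let $t\in Q_z(\delta)$, and let $\tilde t\in T$ be its extension given by Lemma \ref{lem:restrict}. For $C\notin A_z$ we have $\tilde t(C)\geq\delta(z,C)-10>20$. Hence (C2) follows from Proposition \ref{prop:partners}(2) and (3), and moreover $\bar t=\min(\tilde t,20)$ on all of $\CC$. If $t(w)\leq10$, the restriction of $\tilde t$ to $A_w$ lies in $Q_w(\delta)$, and its truncation is again $\min(\tilde t,20)$. This gives (C3).

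Next we describe $S$. By invariance, it is enough to impose the conditions for one $z$ in each orbit. For a given $z$, they only involve the coordinates indexed by the finitely many finite sets $A_w$ with $w\in Z\cap A_z$. Tightness on a finite set is the Boolean combination of linear conditions displayed in \eqref{eq:polytope}. Condition (C4) says that no projection of $T(A_z,\delta')$ to $n+1$ coordinates contains a cube of positive side. Therefore $S$ is defined from finitely many affine inequalities with rational coefficients, by Boolean operations and quantifiers over real variables.

Fourier--Motzkin elimination removes the quantifiers and keeps the coefficients rational. So $S$ is a finite union of sets, each defined by finitely many rational affine equations and strict inequalities. One of them contains $\delta$. It is open in a rational affine subspace, so it contains rational points arbitrarily close to $\delta$.
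\end{proof}

\subsection{The graph and its charts}

Fix $\delta'$ as in Proposition \ref{prop:rational}, and write $Q_z$ and $\bar Q_z$ for $Q_z(\delta')$ and $\bar Q_z(\delta')$. Let $M\geq1$ be an integer such that $M\delta'$ is integral, and put $\eps:=1/M$.

\begin{defi}
Let $V$ be the set of $\eps\ZZ$-valued functions in $\bigcup_{z\in Z}\bar Q_z$. The graph $Y$ has vertex set $V$, and two vertices $u,v$ are adjacent when $\|u-v\|=\eps$. For $z\in Z$, let $Y_z$ be the subgraph spanned by $V_z:=\{u\in V\ |\ u(z)\leq10\}$, and let $o_z\in V_z$ be the truncation of $\delta'(z,\cdot)\in Q_z$.
\end{defi}

The group $G$ acts on $Y$, and the map $z\mapsto o_z$ is equivariant.

\begin{lem}\label{lem:chart}
Truncation is a bijection from the set of $\eps\ZZ$-valued elements of $Q_z$ onto $V_z$. It takes the metric $M\|s-t\|$ to the path metric of $Y_z$, and $Y_z$ is a finite Helly graph. Moreover $V_z$ is the ball of radius $10M$ around $o_z$ in $Y$, and
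\begin{equation}\label{eq:radius}
d_Y(u,o_z)=M\,u(z)\qquad\text{for all }u\in V_z.
\end{equation}
\end{lem}

\begin{proof}
Let $u\in V_z$, say $u\in\bar Q_w$. As $u(z)<20$, we have $z\in A_w$, so (C3) gives $u=\bar t$ with $t\in Q_z$. By (C2), every value of $t$ has the form $t(C)=\delta'(C,H)-u(H)$, and so lies in $\eps\ZZ$. This proves surjectivity.

For $s,t\in Q_z$ we have $\|\bar s-\bar t\|\leq\|s-t\|$. We claim that equality holds when $\|\bar s-\bar t\|\leq1$. Given $C\in A_z$, choose a partner $H$ of $C$ for $s$ with $s(H)\leq6$. Then $\bar t(H)\leq7$, so truncation changes neither $s$ nor $t$ at $H$. By Lemma \ref{lem:tight}(4),
\[
s(C)-t(C)\leq t(H)-s(H)\leq\|\bar s-\bar t\|.
\]
The claim follows by symmetry. Hence truncation is injective, and $\|s-t\|=\eps$ if and only if $\|\bar s-\bar t\|=\eps$.

By (C1) and Lemma \ref{lem:tight}(3), it follows that $Y_z$ is isomorphic to the ball of radius $10M$ around $\delta'(z,\cdot)$ in the Helly graph which Example \ref{ex:lattice} associates with $(A_z,\delta')$. This gives the assertions on $Y_z$ and the inequality $\leq$ in \eqref{eq:radius}. The function $u\mapsto u(z)$ vanishes at $o_z$ and changes by at most $\eps$ along each edge of $Y$. This gives the reverse inequality, and shows that the ball of radius $10M$ around $o_z$ is contained in $V_z$.
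\end{proof}

By (C2), we can choose for each vertex $u$ a point $\zeta(u)\in Z$ with $u(\zeta(u))\leq1$. Then $d_Y(u,o_{\zeta(u)})\leq M$.

\begin{lem}\label{lem:qi}
Let $z,w\in Z$.
\begin{enumerate}
\item If $\sigma(z,w)\leq9$, then $d_Y(o_z,o_w)\leq M(\sigma(z,w)+1)$.
\item If $u,v$ are equal or adjacent vertices with $u(z)\leq1$ and $v(w)\leq1$, then $\sigma(z,w)\leq4$.
\end{enumerate}
The graph $Y$ is connected and locally finite, the action of $G$ on it is cocompact, and $z\mapsto o_z$ is a quasi-isometry.
\end{lem}

\begin{proof}
In (1) we have $o_z(w)=\delta'(z,w)\leq\sigma(z,w)+1\leq10$, and \eqref{eq:radius} applies. In (2), write $u=\bar t$ with $t\in Q_z$. Since $u(w)\leq2$, we have $w\in A_z$ and $\delta'(z,w)\leq t(z)+t(w)\leq3$. We conclude by (C1).

The neighbours of a vertex $u$ lie in the finite set $V_{\zeta(u)}$, and the sets $V_z$ fall into finitely many orbits. So $Y$ is locally finite and the action is cocompact. Following a $\sigma$-geodesic, we can join any $z,w\in Z$ by a chain in $Z$ with at most $\sigma(z,w)+1$ steps, each of length at most $3$. By (1), this gives $d_Y(o_z,o_w)\leq4M(\sigma(z,w)+1)$. Applying (2) along a path from $o_z$ to $o_w$ gives $\sigma(z,w)\leq4d_Y(o_z,o_w)+4$. As every vertex is within $M$ of some $o_z$, the remaining assertions follow.
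\end{proof}

\subsection{The Helly property}

\begin{prop}\label{prop:helly}
The graph $Y$ is Helly.
\end{prop}

\begin{proof}
We check the two conditions of Theorem \ref{thm:CCHO}. By the same theorem, they hold in each $Y_z$.

Consider a family of pairwise intersecting maximal cliques of $Y$, and a vertex $u$ of one of them. All these cliques lie within distance $2$ of $u$. They are therefore maximal cliques of $Y_{\zeta(u)}$, and they have a common vertex.

It remains to show that every edge loop $u_0,u_1,\dots,u_k=u_0$ is null-homotopic in the clique complex of $Y$. We know this for loops contained in some $Y_z$. Put $z_i:=\zeta(u_i)$. By Lemma \ref{lem:qi}(2), consecutive points $z_i$ are joined by $\sigma$-geodesics of length at most $4$. These form a loop in $X$. The space $(X,\sigma)$ is injective, hence contractible, so the loop extends to a continuous map $\psi$ from a disc to $X$.

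Triangulate the disc so that the $k$ boundary points corresponding to the $z_i$ are vertices, and so that the image of each triangle has $\sigma$-diameter at most $1$. Label each vertex $v$ by a point of $Z$ within $1$ of $\psi(v)$, using $z_i$ for the $k$ marked vertices. Adjacent vertices have labels at distance at most $3$. Send a vertex with label $z$ to $o_z$. By Lemma \ref{lem:qi}(1), we can send each edge to a path of length at most $4M$ in $Y$.

The boundary of each triangle goes to a loop of length at most $12M$ through some $o_z$. This loop stays within $6M$ of $o_z$, so it lies in $Y_z$. Hence the image $\ell$ of the boundary of the disc is null-homotopic.

Let $\ell_i$ be the part of $\ell$ from $o_{z_i}$ to $o_{z_{i+1}}$. The labels along it are within $5$ of $z_i$. By Lemma \ref{lem:qi}(1) the corresponding vertices of $Y$ are within $6M$ of $o_{z_i}$, so $\ell_i$ stays within $8M$ of $o_{z_i}$. Fix geodesics $\tau_i$ from $o_{z_i}$ to $u_i$, with $\tau_k=\tau_0$. The path made of $\tau_i$, the edge $u_iu_{i+1}$ and the reverse of $\tau_{i+1}$ has length at most $2M+1$. This path and $\ell_i$ both lie in $Y_{z_i}$, so they are homotopic relative to their endpoints. Therefore the original loop is freely homotopic to $\ell$.
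\end{proof}

\subsection{Proof of the second part of Theorem \ref{thm:model}}

Only the bound on the dimension is left. Let $E:=T(V,d_Y)$ be the injective hull of $V$. The following lemma is a form of the stability of intervals in Helly graphs; compare \cite{Lang,CCGHO}.

\begin{lem}\label{lem:hullpartner}
For every $f\in E$, every $x\in V$ has a partner $y$ with $f(y)\leq3$.
\end{lem}

\begin{proof}
The vertices where $f\leq3$ are at mutual distance at most $6$, so there are finitely many of them. It is thus enough to find, for each $0<\eta<1$, a vertex $y$ with $f(y)\leq3$ and $f(x)+f(y)\leq d_Y(x,y)+\eta$.

By tightness, some vertex $y_0$ satisfies the second inequality. Choose $s\in[1,2)$ with $f(x)+s\in\ZZ$, and consider the integer $r:=d_Y(x,y_0)-f(x)-s$. Then $f(y_0)\leq r+s+\eta$. If $r<0$ we take $y=y_0$.

Otherwise, consider the ball of radius $r$ around $y_0$ and, for each $v\in V$, the ball of radius $\lfloor f(v)+s+\eta\rfloor$ around $v$. The latter radius is at least $f(v)$, so the balls of the second kind intersect pairwise. They meet the first ball, because
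\[
d_Y(y_0,v)-r\leq f(y_0)+f(v)-r\leq f(v)+s+\eta
\]
and the left side is an integer. Let $y$ be a vertex common to all these balls. Then $f(y)=\sup_v(d_Y(y,v)-f(v))\leq s+\eta\leq3$, while $d_Y(x,y)\geq d_Y(x,y_0)-r=f(x)+s$. So $y$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}(2)]
In view of Lemma \ref{lem:qi} and Proposition \ref{prop:helly}, it remains to show that $T(F,d_Y)$ has dimension at most $n$ for every finite $F\subseteq V$. This polyhedron embeds isometrically in $E$. So it suffices to cover $E$ by open sets which embed isometrically in polyhedra of dimension at most $n$.

For $z\in Z$, let $U_z:=\{f\in E\ |\ f(o_z)<M+4\}$. Every $f\in E$ is $1$-Lipschitz by Lemma \ref{lem:tight}(3), and it takes a value at most $3$ by Lemma \ref{lem:hullpartner}. Hence the open sets $U_z$ cover $E$. For $f\in U_z$, the partners given by Lemma \ref{lem:hullpartner} are within $M+7\leq10M$ of $o_z$, so they lie in $V_z$. By Lemma \ref{lem:tight}(4), restriction embeds $U_z$ isometrically in $T(V_z,d_Y)$.

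Since $V_z$ is a ball of the Helly graph $Y$, the metric $d_Y$ agrees on it with the path metric of $Y_z$. By Lemma \ref{lem:chart}, the set $V_z$ embeds isometrically in the injective space $T(A_z,\delta')$ rescaled by $M$, and then so does its injective hull. This polyhedron has dimension at most $n$ by (C4).
\end{proof}

\section{Geometric actions}

We first show that neither the finiteness of the rank nor finite generation can be removed from Theorem \ref{thm:main}, and then prove it.

\subsection{Discussion of the hypotheses of Theorem \ref{thm:main}}

\begin{exm}\label{ex:HV}
Hughes and Valiunas \cite{HV} constructed a group which acts geometrically on the product of the hyperbolic plane with a locally finite tree, and which is not biautomatic. By \cite{CD}, the hyperbolic plane embeds isometrically and equivariantly in a median space, with coarsely dense image. The group therefore acts properly and coboundedly on the $\ell^1$-product of this space with the tree, which is a median space of infinite rank.
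\end{exm}

\begin{exm}
Let $\Gamma$ be the free group on $a_1,a_2,\dots$, and give length $i$ to the edges labelled $a_i$ in its Cayley tree. The vertex set is a median space of rank $1$ on which $\Gamma$ acts properly and transitively. This group is not finitely generated, so it is not Helly.
\end{exm}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:isom}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ be the given median space, let $o\in X$ and put $Z:=\Gamma o$. The hypotheses imply that $Z$ is a net in $X$. Completing $X$ and applying (M5), we embed it equivariantly in a complete connected median space $\hat X$ of rank $n$, whose $\ell^\infty$-metric we denote by $\sigma$. Choose $r>0$ such that every point of $X$ is within $r$ of a point of $Z$, and such that $\sigma(o,go)\leq r$ for all $g$ in a finite generating set. Let $W\subseteq\hat X$ be the union of the balls $B(x,r)$ with $x\in X$.

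These balls are path connected because $\sigma$ is geodesic, so $W$ is connected by the choice of $r$. Contractions are median morphisms, and the median of three real numbers is $1$-Lipschitz for the supremum norm. Hence
\[
\sigma\big(m(x_1,x_2,x_3),m(y_1,y_2,y_3)\big)\leq\max_i\sigma(x_i,y_i),
\]
which shows that $W$ is stable under $m$. The closure of $W$, with the metric $d$, is thus a complete connected $\Gamma$-invariant median space of rank at most $n$. The orbit $Z$ is a net in it.

By Theorem \ref{thm:model}(2), the group $\Gamma$ acts cocompactly on a locally finite Helly graph $Y$ of combinatorial dimension at most $n$, with an equivariant quasi-isometry $Z\to Y$. The action on $Z$ is proper, hence so is the action on $Y$. Finally, Helly groups are biautomatic by \cite[Theorem 1.5]{CCGHO}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:isom}]
By (M3) and the Hopf--Rinow theorem, the closed balls of $X$ are compact. A discrete orbit of a group of isometries is uniformly discrete, so it meets each ball in a finite set. Take a maximal family of orbits at mutual distance at least $1$. Every ball meets only finitely many of them, and their union is $1$-dense, so it is an invariant net. If $G$ is cocompact, a single orbit is already a net. The two assertions now follow from the two parts of Theorem \ref{thm:model}.
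\end{proof}

\end{document}
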